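\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[margin=1.1in]{geometry}

\renewcommand\P{\mathbb P}
\newcommand\E{\mathbb E}
\newcommand\R{\mathbb R}
\newcommand\Var{\mathrm{Var}}
\newcommand\sgn{\mathrm{sgn}}
\newcommand\AGS{\alpha_{\mathrm{AGS}}}
\newcommand\bh{\mathbf h}
\newcommand\bfm{\mathbf m}
\newcommand\one{\mathbf 1}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{maintheorem}{Theorem \ref{thm:main}}
\newtheorem*{temptheorem}{Theorem \ref{thm:temp}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\centering
{\LARGE The Storage Capacity of the Hopfield Model}\\[.5cm]
\parbox{.8\textwidth}{\textit{Abstract}: We prove that the Hopfield model with $N$ sites and $\alpha N$ Bernoulli patterns has a sharp storage capacity $\alpha_c$, given by a variational formula, and that $0.1379<\alpha_c<0.1383$. Below $\alpha_c$, every pattern lies near a local minimum enclosed by an energy barrier of order $N$. Above $\alpha_c$, the lowest energy at a given distance from a pattern strictly decreases with that distance, up to distance $N/2$. The value predicted by Amit, Gutfreund and Sompolinsky is therefore correct to three decimal places; we also show that it is strictly too small. For $\alpha\ge0.1383$, there is no retrieval state at any temperature.}

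}

\section{Introduction}
The model of \citet{hopfield} stores \textit{patterns} $\xi^1,\ldots,\xi^M$, independent and uniform on $\{\pm1\}^N$, in the \textit{Hamiltonian}
\begin{equation}
H(x)=-\frac1{2N}\sum_{k=1}^M\big(x\cdot\xi^k\big)^2,\qquad x\in\{\pm1\}^N.
\end{equation}
We let $M/N$ tend to a \textit{load} $\alpha\in(0,\infty)$. For small $\alpha$, each pattern lies in a deep valley of $H$ \citep{newman}. For large $\alpha$, the suitably normalised free energy approaches that of the Sherrington-Kirkpatrick model \citep{zhao}, which has no patterns in it. The \textit{storage capacity} is the load at which the valleys disappear.

To make this precise, let $\Sigma^k(m)$ be the set of configurations at Hamming distance $\lfloor(1-m)N/2\rfloor$ from $\xi^k$. Their \textit{overlap} $x\cdot\xi^k/N$ is $m+O(1/N)$. The \textit{overlap profile} at inverse temperature $\beta$ is
\begin{equation}
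F^k_N(\beta,m)=\frac1{\beta N}\log\sum_{x\in\Sigma^k(m)}e^{-\beta H(x)},\qquad
F^k_N(\infty,m)=-\frac1N\min_{x\in\Sigma^k(m)}H(x).
\end{equation}
The pattern has a \textit{retrieval state} if $F^k_N(\beta,m')\ge F^k_N(\beta,m)+\delta$ for some $0\le m<m'\le1$ and $\delta>0$ not depending on $N$. At zero temperature, this says that the boundary of some Hamming ball around $\xi^k$ lies higher than the lowest point of the ball by an amount of order $N$.

Let $z$ be a standard Gaussian variable, let $\varphi$ be its density, and put $\mu(s)=\P[|z|\le s]$. Assuming replica symmetry, \citet{ags} predicted that the capacity at zero temperature is
\begin{equation}
\AGS=\max_{s>0}A(s)^2=0.13790\ldots,\qquad A(s)=\frac{\mu(s)}s-2\varphi(s).\label{eqn:ags}
\end{equation}
Calculations with broken replica symmetry later gave $0.144$ \citep{cag}, $0.159$ \citep{tokita} and $0.138186$ \citep{steffankuhn}. \citet{stojnic} studied the same notion of capacity by random duality, and found $0.137906$ and $0.138186$ by evaluating its first two levels numerically.

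Energy barriers were proved to exist for $\alpha$ up to $0.056$ by \citet{newman}, up to $0.071$ by \citet{loukianova94}, and up to about $0.08$ by \citet{talagrand98}. \citet{fst} reached $0.113$ for a related criterion on fixed points. In the other direction, \citet{loukianova97} bounded the distance from a pattern to the nearest local minimum from below, which does not exclude retrieval with a larger error. The limiting free energy has recently been shown to exist \citep{barradurante} and identified \citep{ali}; see also \citet{ccm} for Gaussian patterns. Near capacity the retrieval states are only metastable, so the value of the free energy does not locate the capacity. To our knowledge, neither a sharp threshold nor an upper bound near $0.138$ has been proved.

Our threshold is defined as follows. For a bounded nonincreasing function $\gamma\ge0$, let $D(t)=\int_0^t\gamma$, and let $\Phi_\gamma$ solve the Parisi equation, which we write forward in time:
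\begin{equation}
\partial_t\Phi=\tfrac12\big(\partial_x^2\Phi+\gamma(t)(\partial_x\Phi)^2\big),\qquad\Phi(0,x)=|x|.\label{eqn:pde}
\end{equation}
Set
\begin{align}
\Psi(a,s)&=\inf_{\gamma,\ \Delta>0}\bigg\{\Phi_\gamma(1,s)+\frac\Delta2+\frac{a^2}2\int_0^1\frac{dt}{\Delta+D(t)}\bigg\},\label{eqn:psi}\\
\alpha_c&=\sup\bigg\{\alpha>0:\ s\mapsto\frac{\Psi(\sqrt\alpha,s)}{\sqrt{1+s^2}}\text{ fails to be nonincreasing on }(0,\infty)\bigg\}.\label{eqn:alphac}
\end{align}
An event has \textit{overwhelming probability} if its probability is at least $1-e^{-cN}$ for some $c>0$ and all large $N$.

\begin{theorem}
\label{thm:main}
We have $0.1379<\AGS<\alpha_c<0.1383$, and the following hold.
\begin{enumerate}
\item[(i)] If $\alpha<\alpha_c$, there are $0.9<m<m'\le1$ and $\delta>0$ such that, with overwhelming probability,
\[F^k_N(\infty,m')\ge F^k_N(\infty,m)+\delta\quad\text{for all }k\le M.\]
\item[(ii)] If $\alpha>\alpha_c$, then for all $0\le m<m'\le1$ there is $\delta>0$ such that, with overwhelming probability,
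\[F^k_N(\infty,m')\le F^k_N(\infty,m)-\delta\quad\text{for all }k\le M.\]
\end{enumerate}
\end{theorem}

Since $0\le F^k_N(\beta,m)-F^k_N(\infty,m)\le\beta^{-1}\log2$, part (i) also holds at all sufficiently low temperatures. Our numerical upper bound holds at every temperature.

\begin{theorem}
\label{thm:temp}
Let $\alpha\ge\alpha_0=0.13829$ and $0<\beta\le\infty$. There is a continuous function $f_\beta$, given in Lemma \ref{lem:profile}, such that for each $m\in[0,1]$ and $\delta>0$ we have $\max_k|F^k_N(\beta,m)-f_\beta(m)|\le\delta$ with overwhelming probability. It satisfies
\begin{equation}
f_\beta(m')-f_\beta(m)\le-\tfrac12\big(\sqrt\alpha-\sqrt{\alpha_0}\big)\big(m'^2-m^2\big),\qquad0\le m\le m'\le1.\label{eqn:decay}
\end{equation}
\end{theorem}

For $\alpha>\alpha_0$, the overlap thus has a Gaussian tail under the Gibbs measure on the large deviation scale, at every temperature. The overlap bound of \citet{zhao} works on a finer scale, but requires $\beta<1$ in our normalisation. Theorem \ref{thm:main} describes the energy landscape as follows.

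\begin{corollary}
If $\alpha<\alpha_c$, then for some $\delta>0$, with overwhelming probability, the ball of radius $N/20$ around every pattern contains a local minimum of $H$ from which any path of single flips leaving the ball must climb by $\delta N$. If $\alpha>\alpha_c$ and $0<r'<r\le\frac12$, then with overwhelming probability, for every $k$, all minimisers of $H$ in the ball of radius $rN$ around $\xi^k$ are at distance more than $r'N$ from $\xi^k$.
\end{corollary}
\begin{proof}
For the first claim, minimise $H$ over the ball bounded by $\Sigma^k(m)$. For the second, the pattern matrix has operator norm $O(\sqrt N)$ with overwhelming probability, and then flipping $\eta N$ spins changes $H$ by $O(\sqrt\eta N)$. Apply (ii) to the pair $1-2r<1-2r'$, and then along a sufficiently fine finite grid in $[1-2r',1]$.
\end{proof}

The one deep input to our proof is the Parisi formula of \citet{ali}, quoted as Theorem \ref{thm:parisi}. Its minimiser is not known explicitly, and at zero temperature the replica symmetric value is not optimal. Moreover, the capacity depends on the derivative of the profile, and nothing in the formula makes this derivative evidently monotone in $\alpha$.

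Our strategy avoids computing the minimiser. However replica symmetry is broken, the smallest overlap in the Parisi measure obeys the equations of \citet{ags}, with $\tanh$ replaced by an unknown increasing function $u$. Such equations appear in the physics of analogue networks \citep{shiinofukai}. We bound the capacity over all increasing $u$, and find that none improves on the sign function by as much as $0.3$ percent. This gives the upper bound, while a comparison with the heat equation gives the lower bound. For sharpness, we use the fact that $\Psi$ is jointly convex and is also an infimum of sums of a function of $a$ and a function of $s$. Together these control its mixed derivative. We do all of this for Gaussian patterns first, and then pass to Bernoulli patterns.

Finally, we note that the capacity studied here is the static one of \citet{ags}. Part (ii) does not exclude shallow local minima, or traps of other shapes. We control the dynamics started exactly at a pattern only for $\alpha\le0.129$; see Remark \ref{rem:newman}. The numerical work in the proofs consists of evaluating standard functions at a few points.

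\section{Overlap Profiles}
\label{sec:profiles}
We write $a=\sqrt\alpha$ throughout, and $\|U\|$ for the $L^2$ norm of a random variable $U$. Let
\begin{equation}
w(m)=\inf_s\big\{\E|z+s|-sm\big\}.
\end{equation}
Since $\E|z+s|=s\mu(s)+2\varphi(s)$ for $s\ge0$, we have $w(\mu(s))=2\varphi(s)$. The function $w$ is concave and decreasing on $[0,1]$. If $|U|\le1$, then $\E[(z+s)U]\le\E|z+s|$ for all $s$, so
\begin{equation}
\E[zU]\le w(\E U).\label{eqn:iso}
\end{equation}

In the \textit{Gaussian model}, $\xi^1=\one=(1,\ldots,1)$ and the other patterns are standard Gaussian vectors. Let $G$ be the matrix whose rows are these vectors divided by $\sqrt N$. On $\Sigma(m)=\Sigma^1(m)$, we have $-H(x)=\frac12Nm^2+\frac12|Gx|^2+O(1)$. If $\nu$ is the centred Gaussian law with covariance $I/\beta$, then
\begin{equation}
e^{\beta|Gx|^2/2}=\int e^{\beta y\cdot Gx}\,\nu(dy).\label{eqn:hs}
\end{equation}
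Under $\nu$, the variable $T=|y|^2/N$ has density $e^{\beta NR(T)+o(N)}$, where
\[R(T)=\frac\alpha{2\beta}\Big(1+\log\frac{\beta T}\alpha\Big)-\frac T2.\]
Let $\sigma_T$ be the uniform probability measure on the sphere $|y|^2=TN$.

For $\beta<\infty$, let $\Gamma_\beta$ be the set of nonincreasing $\gamma:[0,\infty)\to[0,\beta]$ that equal $\beta$ near $0$. Let $\Phi_{\beta,\gamma}$ solve (\ref{eqn:pde}) with the initial condition replaced by $\beta^{-1}\log(2\cosh\beta x)$. We use some standard facts \citep{ac15,ac17,jt}. For either initial condition, $\Phi$ is even, convex and $1$-Lipschitz in $x$, and
\begin{equation}
\Phi(T,h)=\sup_{|v|\le1}\E\bigg[\Phi\Big(0,\,h+B_T+\int_0^T\gamma(T-t)v_t\,dt\Big)-\frac12\int_0^T\gamma(T-t)v_t^2\,dt\bigg],\label{eqn:control}
\end{equation}
where $B$ is a Brownian motion and $v$ is progressively measurable. Changing $\gamma$ changes $\Phi$ by at most half the $L^1$ distance. For $\beta<\infty$, the spatial derivatives of $\Phi$ are bounded and continuous, and Duhamel's formula holds.

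\begin{theorem}[\citealp{ali}]
\label{thm:parisi}
Let $G$ be $n\times N$ with independent $N(0,1/N)$ entries, where $n/N\to\alpha$. Fix $\beta,T\in(0,\infty)$ and $\bh\in\R^\ell$. Let $b=\sum_{k\le\ell}h_k\xi^k$, where the $\xi^k$ are Bernoulli patterns independent of $G$. Then
\begin{multline}
\lim_{N\to\infty}\frac1{\beta N}\E\log\sum_x\int e^{\beta(y\cdot Gx+b\cdot x)}\sigma_T(dy)\\
=\min_{\gamma\in\Gamma_\beta}\bigg\{\E\,\Phi_{\beta,\gamma}(T,b_1)+\frac\alpha2\int_0^T\Big(\frac1{D(t)}-\frac1{\beta t}\Big)dt\bigg\}.\label{eqn:parisi}
\end{multline}
Moreover, $\Phi_{\beta,\gamma}(T,h)$ is a concave function of $h^2$.
\end{theorem}

This is the formula at fixed radius that Ali et al.\ establish in proving their Theorem 1.3, before integrating over the radius; the concavity is in their Section 2. In their notation, $T=\alpha r^2/\beta$ and $\gamma(t)=\beta\zeta([0,1-t/T])$. After summing over $x$, it is also the formula for the spherical perceptron, proved by \citet{openai} for bounded activations and by \citet{fusohn} for random Lipschitz activations.

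When $\ell=1$, a change of signs turns $b$ into a constant field $h$, and we write $\Psi_\beta(T,h)$ for (\ref{eqn:parisi}). As a limit of convex functions, $\Psi_\beta$ is jointly convex in $(\sqrt T,h)$. For general $\ell$, Jensen's inequality shows that (\ref{eqn:parisi}) is at most $\Psi_\beta(T,|\bh|)$, as Ali et al.\ observe.

We will often use the fact that a convex function which is touched from above at a point by a differentiable function is differentiable there, with the same gradient. For example, freezing the minimiser in (\ref{eqn:parisi}) shows that $\Psi_\beta$ is differentiable in $h$.

\begin{lemma}
\label{lem:root}
Fix $\beta,T,h\in(0,\infty)$. Let $\gamma$ attain $\Psi_\beta(T,h)$, and set it to zero on $[T,\infty)$. Put
\[t_0=\sup\{t:\gamma(t)>0\},\quad\tau=\sqrt{T-t_0},\quad d=D(T),\quad u=\partial_x\Phi_{\beta,\gamma}(t_0,\cdot),\quad U=u(h+\tau z).\]
Then $u$ is odd and nondecreasing, $|u|\le1$, $\tau>0$, and
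\begin{gather}
\partial_h\Psi_\beta=\E U\ge\E\tanh\beta\big(h+\sqrt Tz\big),\qquad
2\,\partial_T\big(\Psi_\beta+R\big)=\frac{\E[zU]}\tau+\frac\alpha d-1,\label{eqn:derivs}\\
\|U\|\le\frac{a\tau}d,\qquad\frac{a\sqrt T}d\le1+\frac{2a}{\beta\sqrt T}.\label{eqn:optimal}
\end{gather}
\end{lemma}
\begin{proof}
Write $\Phi=\Phi_{\beta,\gamma}$. The properties of $u$ follow from those of $\Phi$. After time $t_0$, (\ref{eqn:pde}) is the heat equation, so $\partial_h\Psi_\beta=\partial_x\Phi(T,h)=\E U$. The function $v=\partial_x\Phi$ solves $\partial_tv=\frac12\partial_x^2v+\gamma v\,\partial_xv$. The last term is odd in $x$ and nonnegative for $x>0$, and the heat semigroup preserves such functions. Duhamel's formula therefore gives the lower bound on $\E U$.

Next, set $\gamma$ to zero on $[t_0-\eta,t_0]$ for small $\eta$, and let $\kappa=\int_{t_0-\eta}^{t_0}\gamma>0$. By Duhamel's formula, $\Phi(T,h)$ decreases by
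\[\frac12\int_{t_0-\eta}^{t_0}\gamma(t)\,\E\Big[v\big(t,h+\sqrt{T-t}\,z\big)^2\Big]dt=\frac\kappa2\big(\|U\|^2+o(1)\big)\qquad(\eta\to0).\]
The integral in (\ref{eqn:parisi}) increases by at most $(\tau^2+\eta)\kappa/(d-\kappa)^2$. Minimality gives $\|U\|^2\le\alpha\tau^2/d^2$. Since $\E U>0$, this forces $\tau>0$. The functional with $\gamma$ frozen is then smooth near $(T,h)$, and it touches $\Psi_\beta$ from above. Since $\partial_x^2\Phi(T,h)=\E[zU]/\tau$, we obtain the derivative in $T$.

Finally, shift $\gamma$ to the right by $\eta$ and give it the value $\beta$ on $[0,\eta)$. The initial condition $\phi$ satisfies $\phi''+\beta\phi'^2=\beta$, so $\Phi(T,h)$ becomes $\Phi(T-\eta,h)+\beta\eta/2\le\Phi(T,h)+\beta\eta/2$. The integral becomes at most $\int_0^T\big((D+\beta\eta)^{-1}-(\beta t+\beta\eta)^{-1}\big)dt$. Differentiating at $\eta=0$ and using $D(t)\le\min(\beta t,d)$,
\[\frac1\alpha\ge\int_0^T\Big(\frac1{D(t)^2}-\frac1{\beta^2t^2}\Big)dt\ge\int_{d/\beta}^T\Big(\frac1{d^2}-\frac1{\beta^2t^2}\Big)dt\ge\frac T{d^2}-\frac2{\beta d}.\]
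Thus $X=a\sqrt T/d$ satisfies $X^2\le1+2aX/(\beta\sqrt T)$, which gives the last inequality.
\end{proof}

\begin{lemma}
\label{lem:profile}
In the Gaussian model, $F^1_N(\beta,m)$ converges in probability to a continuous function $f_\beta(m)$ of $m\in[0,1]$, given by
\begin{align}
f_\beta(m)&=\tfrac12m^2+\max_{T>0}\big\{L_\beta(T,m)+R(T)\big\},&L_\beta(T,m)&=\inf_h\big\{\Psi_\beta(T,h)-hm\big\},\label{eqn:fbeta}\\
f_\infty(m)&=\tfrac12m^2+\tfrac12\rho(m)^2,&\rho(m)&=\inf_s\big\{\Psi(a,s)-sm\big\}.\label{eqn:finfty}
\end{align}
Here $\rho(m)$ is the limit of $\max_{\Sigma(m)}|Gx|/\sqrt N$. Moreover, $\Psi_\beta(1,s)\to\Psi(a,s)$ as $\beta\to\infty$, and
\begin{equation}
am+w(m)\le\rho(m)\le a+w(m).\label{eqn:rho}
\end{equation}
\end{lemma}
\begin{proof}
Consider $(\beta N)^{-1}\log\sum_{x\in\Sigma(m)}\int e^{\beta y\cdot Gx}\sigma_T(dy)$ for $m\in[-1,1]$. It concentrates around its mean, and is Lipschitz in $\sqrt T$ with constant $\|G\|_{\rm op}$. It is also asymptotically equicontinuous in $m$. Indeed, flipping $j$ spins changes $y\cdot Gx$ by at most $2\|G\|_{\rm op}\sqrt{TNj}$, and a map which flips $j$ spins is at most $\binom Nj$-to-one.

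Any subsequential limit $L$ is therefore continuous, and satisfies $\max_m\{L(T,m)+hm\}=\Psi_\beta(T,h)$. The maximiser must equal $\partial_h\Psi_\beta$, which is continuous in $h$ and takes every value in $(-1,1)$ by (\ref{eqn:derivs}) and symmetry. Hence $L=L_\beta$. Laplace's method in (\ref{eqn:hs}) gives (\ref{eqn:fbeta}).

We next show that $\Psi_\beta(1,s)\to\Psi(a,s)$. The two initial conditions differ by at most $\beta^{-1}\log2$. Given $(\gamma,\Delta)$ in (\ref{eqn:psi}), raise $\gamma$ to $\beta$ on $[0,\Delta/\beta)$. This increases $\Phi$ by at most $\Delta/2$, and the integral in (\ref{eqn:parisi}) is then at most $\int_0^1(\Delta+D)^{-1}+o(1)$. Conversely, given $\gamma\in\Gamma_\beta$, take $\Delta=1/\beta$. Since $D(t)\le\beta t$,
\[\int_0^1\Big(\frac1D-\frac1{\beta t}\Big)dt\ge\int_0^1\Big(\frac1{\Delta+D}-\frac1{\Delta+\beta t}\Big)dt=\int_0^1\frac{dt}{\Delta+D}-\frac{\log(1+\beta^2)}\beta.\]
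These two bounds prove the convergence.

Restricting $y$ to a small cap shows that every limit point of $\E\max_{\Sigma(m)}|Gx|/\sqrt N$ is within $o(1)$ of $L_\beta(1,m)$ as $\beta\to\infty$, uniformly in $m$. So this sequence converges to a continuous concave function $\rho$ with $\max_m\{\rho(m)+sm\}=\Psi(a,s)$. Gaussian concentration and convex duality give (\ref{eqn:finfty}).

The choice $\gamma=0$, $\Delta=a$ gives $\Psi(a,s)\le\E|z+s|+a$, which is the upper bound in (\ref{eqn:rho}). For the lower bound, let $x^\perp$ be the component of $x$ orthogonal to $\one$. The vector $G\one$ has length $(a+o(1))\sqrt N$, and is independent of the restriction of $G$ to $\one^\perp$. Rotate it onto the first axis. Then, uniformly on $\Sigma(m)$,
\begin{equation}
\frac{Gx}{\sqrt N}=\Big(am+\frac{g\cdot x^\perp}N+o(1),\ \frac{G'x^\perp}{\sqrt N}\Big),\label{eqn:split}
\end{equation}
where $g$ is a standard Gaussian vector and $G'$ is an independent matrix like $G$ with one row fewer. The maximum of $g\cdot x^\perp/N$ is attained by putting the minus signs on the smallest coordinates of $g$, and it tends to $w(m)$.
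\end{proof}

\section{Slope Bounds}
In this section we estimate the slope of $f_\beta$ and its dependence on the load. We use the following values, rounded to six places.
\[\begin{array}{c|cccccc}
s&1&1.7&2&2.1&2.13&2.14\\\hline
\mu(s)&.682689&.910869&.954500&.964271&.966828&.967645\\
2\varphi(s)&.483941&.188098&.107982&.087967&.082559&.080815
\end{array}\]
The function $s^2A'(s)=2\varphi(s)(s+s^3)-\mu(s)$ vanishes at $0$ and has derivative $2\varphi(s)s^2(2-s^2)$. It is positive at $2.13$, and lies in $(-0.003,0)$ at $2.14$. So $A$ increases from $0$ to a maximum at some $s_*\in(2.13,2.14)$, and then decreases to $0$. Also $0\le A(s_*)-A(2.14)\le0.01\cdot0.003/2.13^2$, whence
\begin{equation}
0.371354<A(s_*)<0.37137.\label{eqn:Amax}
\end{equation}
In particular, $\AGS>0.1379$.

If $U=\sgn(s+z)$, then $\E[U(1/s-z)]=A(s)$. The next lemma shows that no monotone function does much better than $A(s_*)$.

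\begin{lemma}
\label{lem:monotone}
Let $s>0$, let $u$ be bounded, odd and nondecreasing, and put $U=u(s+z)$. Then
\[\E U\le s\|U\|\qquad\text{and}\qquad\E\big[U(1/s-z)\big]\le\sqrt{\alpha_0}\,\|U\|.\]
If $s\le2$, then $\alpha_0$ may be replaced by $0.1377$.
\end{lemma}
\begin{proof}
Let $Y=|s+z|$, so that $\E[\sgn(s+z)\,|\,Y]=\tanh(sY)$. Then $\E U=\E[u(Y)\tanh(sY)]$ and
\[\E\tanh^2(sY)=\E\tanh(s^2+sz)=\E\big[\tanh(s^2+sz)-\tanh(sz)\big]\le s^2,\]
which proves the first claim. Similarly,
\[\E\big[U(1/s-z)\big]=\E\big[u(Y)K_s(Y)\big],\qquad K_s(y)=(s+1/s)\tanh(sy)-y.\]
The function $K_s$ is concave on $[0,\infty)$, vanishes at $0$, tends to $-\infty$, and has $\E K_s(Y)=A(s)$.

Call $Q$ \textit{admissible} if $\E Q(Y)=A(s)$ and, for some $y_0$, we have $Q\le K_s$ on $[0,y_0]$ and $Q\ge K_s$ on $[y_0,\infty)$. In that case $(u(y)-u(y_0))(Q-K_s)(y)\ge0$ for all $y\ge0$, so
\[\E\big[u(Y)K_s(Y)\big]\le\E\big[u(Y)Q(Y)\big]\le\|Q(Y)\|\,\|U\|.\]
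It remains to find an admissible $Q$ of small norm.

For $s\le1$, take $Q=\lambda\max(K_s,0)$, with $\lambda\in[0,1]$ chosen to give the right mean. With $\theta=sy$, we have $K_s(y)=s\tanh\theta-(\theta-\tanh\theta)/s\le2\tanh\theta-\theta<0.54$. Hence $\|Q(Y)\|^2\le0.54\,A(1)<0.11$.

For $s$ in an interval with left endpoint $s_0\ge1$, choose $r\in(0,1)$ and take $Q(y)=c\min(y/r,1)$, with $c$ chosen to give the right mean. By concavity, $Q$ is admissible if $c\le K_s(r)$, and we have $K_s(r)\ge K_{s_0}(r)$. On $[0,r]$, the density of $Y$ is
\[\varphi(s-y)+\varphi(s+y)\le\varphi(s_0-y)+\varphi(s_0+y)\le2\varphi(s_0)\cosh(s_0r).\]
So if $p\ge2r\varphi(s_0)\cosh(s_0r)$, then $\min(Y/r,1)$ has mean at least $1-p/2$ and variance at most $p/3$. If also $A\le\bar A$ on the interval, then
\[c\le\frac{\bar A}{1-p/2},\qquad\|Q(Y)\|^2\le\bar A^2\Big(1+\frac p{3(1-p/2)^2}\Big).\]
Four intervals suffice.
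\[\begin{array}{c|c|c|c|c|c|c}
s&r&\bar A&p&c\le&K_{s_0}(r)\ge&\|Q(Y)\|^2\le\\\hline
{}[1,1.7]&.5&.3478&.273&.403&.424&.1358\\
{}[1.7,2]&.14&.36927&.0271&.375&.394&.1377\\
{}[2,2.1]&.095&.371211&.0105&.3732&.374&.13829\\
{}[2.1,\infty)&.086&.37137&.0077&.3729&.374&.13828
\end{array}\]
In each row $Q$ is admissible and has the required norm.
\end{proof}

\begin{temptheorem}[Gaussian Version]
If $\alpha\ge\alpha_0$, then (\ref{eqn:decay}) holds for all $0<\beta\le\infty$. If only $\alpha\ge0.1379$, then $f_\infty$ is still strictly decreasing on $[0,0.92]$.
\end{temptheorem}
\begin{proof}
Fix $\beta<\infty$ and $m\in(0,1)$. Let $T$ attain the maximum in (\ref{eqn:fbeta}), and let $-h$ be the left derivative of the concave function $L_\beta(T,\cdot)$ at $m$. Using the same $T$ for overlaps below $m$, we see that the upper left Dini derivative of $f_\beta$ at $m$ is at most $m-h$.

By duality, $\partial_h\Psi_\beta(T,h)=m$, so $h>0$ and Lemma \ref{lem:root} applies with $\E U=m$. The function $L_\beta(\cdot,m)$ is convex in $\sqrt T$, and is touched from above at $T$ by $\Psi_\beta(\cdot,h)-hm$. Since $T$ is a maximiser, $\partial_T(\Psi_\beta+R)=0$. Now (\ref{eqn:derivs}) and (\ref{eqn:optimal}) give
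\begin{equation}
m=\E U,\qquad\tau=\E[zU]+\frac{\alpha\tau}d\ge\E[zU]+a\|U\|.\label{eqn:rootags}
\end{equation}
With equality and $u(x)=\tanh\beta x$, these would be the equations of \citet{ags}. Apply Lemma \ref{lem:monotone} to $u(\tau\,\cdot)$ with $s=h/\tau$. For $\alpha\ge\alpha_0$,
\begin{equation}
h-m\ge s\Big(a\|U\|-\E\big[U(1/s-z)\big]\Big)\ge\big(a-\sqrt{\alpha_0}\big)s\|U\|\ge\big(a-\sqrt{\alpha_0}\big)m.\label{eqn:slope}
\end{equation}
Since $f_\beta$ is continuous, this bound on its Dini derivative integrates to (\ref{eqn:decay}). The case $\beta=\infty$ follows because $f_\beta\to f_\infty$.

Now let $\alpha\ge0.1379$ and $m\le0.92$. We have $0.172<w(0.92)<0.173$ and $w(0)>0.79$, so (\ref{eqn:rho}) and concavity of $w$ give $\rho(m)>0.513$. From $f_\beta\ge f_\infty$ and $L_\beta(T,m)\le\sqrt T\rho(m)+\beta^{-1}\log2$, we get
\[\big(\sqrt T-\rho(m)\big)^2\le\frac{2\log2}\beta+\frac\alpha\beta\Big(1+\log\frac{\beta T}\alpha\Big).\]
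For large $\beta$, uniformly in $m$, it follows that $\sqrt T\ge0.512$, and then (\ref{eqn:optimal}) gives $\tau\ge0.51\|U\|\ge0.51m$. If $s>2$, then $h=s\tau\ge1.02m$. If $s\le2$, then (\ref{eqn:slope}) holds with $0.1377$ in place of $\alpha_0$. In both cases $h-m\ge10^{-4}m$. Integrating and letting $\beta\to\infty$ completes the proof.
\end{proof}

We turn to the dependence on the load.

\begin{lemma}
\label{lem:load}
On $(0,\infty)^2$, the function $\Psi$ is convex and continuously differentiable, and
\begin{equation}
\partial_s\Psi(a,s)\ge\mu(s),\qquad\Psi(a,s)<a+\E|z+s|.\label{eqn:psibounds}
\end{equation}
For each $s\ge1.65$, the function $a\mapsto\partial_s\log\Psi(a,s)$ is strictly decreasing on $[0.37,0.372]$.
\end{lemma}
\begin{proof}
By (\ref{eqn:control}), $\Phi_\gamma(1,s)$ is jointly convex in $(\gamma,s)$, as in \citet{ac15}. The function $(a,y)\mapsto a^2/y$ is jointly convex for $y>0$. So the functional in (\ref{eqn:psi}) is jointly convex in all its arguments, and $\Psi$ is convex.

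Fix $(a,s)$, and freeze the minimiser $\gamma$ of $\Psi_\beta(1,s)$ at load $a^2$. At any other point $(a',s')$, the functional in (\ref{eqn:parisi}) equals $\psi_\beta(s')+\frac12a'^2I_\beta$, where $\psi_\beta=\Phi_{\beta,\gamma}(1,\cdot)$. Both $\psi_\beta(s)$ and $I_\beta$ are nonnegative, and hence bounded as $\beta\to\infty$. By Lemma \ref{lem:root}, $\psi_\beta'(x)=\E u(x+\tau z)$, with $|u|\le1$ and
\[\tau\ge(1-o(1))\,\psi_\beta'(s),\qquad\psi_\beta'(s)\ge\mu(s)-o(1).\]
Each derivative of $\psi_\beta$ is therefore bounded in terms of $\mu(s)$ alone, for large $\beta$. By (\ref{eqn:iso}), $\psi_\beta''(s)\le w(\psi'_\beta(s))/\tau$. Passing to a subsequential limit, we obtain a smooth function $\psi$ and a number $I$ with
\begin{equation}
\Psi(a',s')\le\psi(s')+\tfrac12a'^2I,\quad\text{with equality at }(a,s).\label{eqn:touch}
\end{equation}
Thus $\Psi$ is differentiable at $(a,s)$, with $\partial_a\Psi=aI$ and $m:=\partial_s\Psi=\psi'(s)\ge\mu(s)$. Also $\psi''(s)\le w(m)/m\le2\varphi(s)/m$.

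The Hessians of the functions on the right of (\ref{eqn:touch}) are bounded locally uniformly in $(a,s)$. So $\Psi$ is locally semiconcave as well as convex, and its gradient is locally Lipschitz. Almost everywhere,
\[0\preceq\nabla^2\Psi\preceq\begin{pmatrix}\partial_a\Psi/a&0\\0&2\varphi(s)/m\end{pmatrix}.\]
A symmetric matrix between $0$ and the identity has off-diagonal entries at most $\frac12$ in absolute value. After rescaling, this gives $(\partial_a\partial_s\Psi)^2\le2\varphi(s)\,\partial_a\Psi/(4am)$.

By (\ref{eqn:rho}), $a\mu(s)\le\Psi(a,s)-\E|z+s|\le a$ for all $a>0$, so convexity in $a$ gives $\partial_a\Psi\ge\mu(s)$. For $0.37\le a\le0.372$, we conclude that
\[\bigg(\frac{\Psi\,\partial_a\partial_s\Psi}{\partial_a\Psi\,\partial_s\Psi}\bigg)^2\le\frac{2\varphi(s)\big(0.372+\E|z+s|\big)^2}{1.48\,\mu(s)^4}.\]
The numerator has logarithmic derivative at most $2/s-s$, so the right side decreases for $s\ge1.65$. At $s=1.65$ it is less than $0.205\cdot2.07^2/(1.48\cdot0.9^4)<0.91$. Hence $\partial_a\partial_s\log\Psi\le-0.04\,\mu(s)^2/\Psi^2$ almost everywhere in the stated region. Integrating in $a$ and using continuity of $\partial_s\Psi$ proves the monotonicity.

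It remains to prove the strict inequality in (\ref{eqn:psibounds}). In (\ref{eqn:psi}), let $\gamma$ equal $\kappa$ on $[0,\eta)$ and $0$ afterwards, and let $\Delta=a-\kappa\eta$. At $\kappa=0$ the functional equals $a+\E|z+s|$. Since $\Phi_\gamma(\eta,x)=\kappa^{-1}\log\E e^{\kappa|x+\sqrt\eta z|}$, its derivative in $\kappa$ at $0$ is
\[\tfrac12\,\E\,V\big(s+\sqrt{1-\eta}\,z\big)-\tfrac12\eta+\tfrac14\eta^2,\qquad V(x)=\Var\big(|x+\sqrt\eta z|\big).\]
We have $V\le\eta$ everywhere, and $V(x)\le(1-c)\eta$ for $|x|\le\sqrt\eta$, with $c>0$ universal. The derivative is thus at most $-c'\eta^{3/2}+\eta^2/4$ with $c'=c'(s)>0$, which is negative for small $\eta$.
\end{proof}

\section{Main Result}

\begin{maintheorem}[Gaussian Version]
We have $\AGS<\alpha_c\le\alpha_0$. If $\alpha<\alpha_c$, there are $0.9<m<m'\le1$ with $w(m)\le a$ and $f_\infty(m)<f_\infty(m')$. If $\alpha>\alpha_c$, then $f_\infty$ is strictly decreasing on $[0,1]$.
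\end{maintheorem}
\begin{proof}
For $s>0$, let $m_s=\partial_s\Psi(a,s)$, so that $\rho(m_s)=\Psi(a,s)-sm_s$. The derivative of the function in (\ref{eqn:alphac}) has the sign of
\[\Xi(a,s)=(1+s^2)\,\partial_s\Psi-s\Psi=m_s-s\rho(m_s).\]
Since $0\le\rho(m)\le\rho(m_s)+s(m_s-m)$,
\begin{equation}
\Xi(a,s)>0\quad\Longrightarrow\quad f_\infty(m)<f_\infty(m_s)\text{ for all }m<m_s\text{ close to }m_s.\label{eqn:barrier}
\end{equation}
Together with (\ref{eqn:decay}), this gives $\alpha_c\le\alpha_0<0.372^2$. On the other hand, (\ref{eqn:psibounds}) gives
\begin{equation}
\Xi(a,s)>(1+s^2)\mu(s)-s\big(a+s\mu(s)+2\varphi(s)\big)=s\big(A(s)-a\big).\label{eqn:lower}
\end{equation}
Thus $\Xi(a,s_*)>0$ at $a=A(s_*)$, and by continuity for slightly larger $a$. Hence $\alpha_c>\AGS$.

The key step is the following claim. \textit{Suppose that $0.37<a_1\le0.372$, and that some $s>0$ has $\Xi(a_1,s)\ge0$ and $\partial_s\Psi(a_1,s)\ge0.92$. Then there is $s'\ge1.65$ with $\Xi(a_2,s')>0$ for all $a_2\in[0.37,a_1)$.} To prove it, work at load $a_1^2$. By (\ref{eqn:rho}), $\Xi(a_1,\cdot)$ tends to $-\infty$, so it vanishes at some $s'\ge s$. There $m_{s'}\ge0.92$, and
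\[s'=\frac{m_{s'}}{\rho(m_{s'})}\ge\frac{0.92}{0.372+0.173}>1.65.\]
Since $\Xi/\Psi=(1+s^2)\,\partial_s\log\Psi-s$, the claim follows from Lemma \ref{lem:load}.

Suppose $\alpha>\alpha_c$. By the Gaussian version of Theorem \ref{thm:temp}, we need only consider $\alpha\le\alpha_0$ and $m\in(0.92,1)$. The concave function $\rho$ is absolutely continuous. Where it is differentiable, put $s=-\rho'(m)$, which is positive since $\rho(m)<\rho(0)$ by (\ref{eqn:rho}). Then $m=m_s$ and $f_\infty'(m)=\Xi(a,s)$. If this were nonnegative, the claim would give $\alpha_c\ge\alpha$. So $f_\infty$ is strictly decreasing.

Suppose $0.37^2\le\alpha<\alpha_c$. Choose $a_1>a$ and $s$ with $a_1^2\ge0.1379$ and $\Xi(a_1,s)>0$. At load $a_1^2$, the profile decreases on $[0,0.92]$, so (\ref{eqn:barrier}) forces $\partial_s\Psi(a_1,s)>0.92$. By the claim, $\Xi(a,s')>0$ for some $s'\ge1.65$. At load $\alpha$, we have $m_{s'}\ge\mu(1.65)>0.9$ and $w(m_{s'})<0.205<a$, so (\ref{eqn:barrier}) gives the required pair.

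Finally, suppose $a<0.37$. Choose $s\ge s_*$ with $a<A(s)\le2a$. Then $\Xi(a,s)>0$ by (\ref{eqn:lower}). Since $s>2$, we have $m_s\ge\mu(s)>0.95>6s\varphi(s)$. Hence $w(m_s)\le2\varphi(s)<A(s)/2\le a$, and (\ref{eqn:barrier}) applies again.
\end{proof}

Bernoulli patterns cannot simply be replaced by Gaussian ones, because a configuration in $\Sigma^1(m)$ may gain energy by aligning with other patterns. We first show that it is enough to retain boundedly many of them. This reduction is due to \citet{ali} for the free energy; we give a proof for the profile. In the \textit{mixed model}, $\xi^1,\ldots,\xi^\ell$ are Bernoulli and the other patterns are Gaussian. Let $\tilde F_{N,\ell}(\beta,m)$ be its profile around $\xi^1$.

\begin{lemma}
\label{lem:mixed}
Fix $0<\beta\le\infty$, $m\in[0,1]$ and $\delta>0$. There are $\ell$ and deterministic numbers $\lambda_N$ such that $F^1_N(\beta,m)$ and $\tilde F_{N,\ell}(\beta,m)$ are each within $\delta$ of $\lambda_N$ with overwhelming probability.
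\end{lemma}
\begin{proof}
We may assume $\beta<\infty$, and by a change of signs that $\xi^1=\one$. For a set $S$ of vectors $y=(y_2,\ldots,y_M)$, put
\[Z_S=\sum_{x\in\Sigma(m)}\int_S\exp\Big(\sum_{k\ge2}\sum_i\theta_{ki}\xi^k_i\Big)\nu(dy),\qquad\theta_{ki}=\frac{\beta y_kx_i}{\sqrt N}.\]
Write $Z$ when $y$ is unrestricted. By (\ref{eqn:hs}), either profile is $\frac12m^2+(\beta N)^{-1}\log Z+O(1/N)$. Given $x$, the tilted law of $y$ is Gaussian with covariance $I/\beta$ and mean $(x\cdot\xi^k/\sqrt N)_k$. By the operator norm bound on the patterns, there is $C$, not depending on $\ell$, such that $S=\{|y|^2\le CN\}$ satisfies $Z/2\le Z_S\le Z$ with overwhelming probability in both models.

The ball $S$ is covered by the polynomially many sets
\[S_J=\{y\in S:y_k^2\le CN/\ell\text{ for all }k\notin J\},\qquad|J|=\ell-1.\]
Each $\log Z_{S_J}$ is convex and $\beta\sqrt{CN}$-Lipschitz in the pattern entries. By Gaussian concentration and the convex concentration inequality of \citet{talagrand95}, it is within $\eta N$ of its mean with overwhelming probability, for any $\eta>0$. Fix $J=\{2,\ldots,\ell\}$. In the Bernoulli model the mean is the same for every index set, so $\log Z$ concentrates around $\E\log Z_{S_J}$.

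In the mixed model, the law of $(y_k)_{k>\ell}$ under the averaged Gibbs measure of $Z_S$ is rotation invariant. Concentration on the sphere gives $\E[1-Z_{S_J}/Z_S]\le2Me^{-(M-\ell)/2\ell}$. By Markov's inequality, $\log Z$ concentrates around $\E\log Z_{S_J}$ in this model as well.

To compare the two means, we interpolate as in \citet{carmonahu}. For $k>\ell$, replace $\xi^k_i$ by $\sqrt t\,\xi^k_i+\sqrt{1-t}\,g^k_i$, with $g^k_i$ standard Gaussian. For these entries, $|\theta_{ki}|\le\kappa=\beta\sqrt{C/\ell}$. Let $\psi$ be $\log Z_{S_J}$ as a function of one such entry, and consider the segment joining the two values of the entry for $\xi^k_i=\pm1$. By Gaussian integration by parts, this entry contributes to $\frac d{dt}\E\log Z_{S_J}$ half the expected difference between the average of $\psi''$ over the segment and its average at the endpoints.

Writing $\langle\cdot\rangle$ for the Gibbs average, $|\psi'''|\le8\kappa\langle\theta_{ki}^2\rangle$. Moving along the segment changes $\langle\theta_{ki}^2\rangle$ by a factor of at most $e^{4\kappa}$. Since $\sum\theta_{ki}^2\le\beta^2CN$, the two means differ by at most $8\kappa e^{4\kappa}\beta^2CN$. Taking $\ell$ large completes the proof.
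\end{proof}

Next we show that the retained patterns do not help in the cases we need.

\begin{lemma}
\label{lem:universal}
Fix $0<\beta\le\infty$ and $m\in[0,1]$. Suppose that either
\begin{enumerate}
\item[(a)] $f_\beta$ is nonincreasing on $[m,1]$, or
\item[(b)] $\beta=\infty$, $m\ge\frac34$ and $w(m)\le a$.
\end{enumerate}
Then $\tilde F_{N,\ell}(\beta,m)\to f_\beta(m)$ in probability for every $\ell$.
\end{lemma}
\begin{proof}
Deleting $\xi^2,\ldots,\xi^\ell$ lowers the profile, so only the upper bound needs proof. Let $G$ be formed from the Gaussian patterns, and let $\bfm(x)=(x\cdot\xi^k/N)_{k\le\ell}$, so that $-H(x)=\frac12N|\bfm(x)|^2+\frac12|Gx|^2$.

For (a), we show that $\tilde F_{N,\ell}(\beta,m)\le\max_{[m,1]}f_\beta+o(1)$ in probability, with no assumption on $f_\beta$. It suffices to do this for $\beta<\infty$. Use (\ref{eqn:hs}), and fix $T>0$, $h\in\R$ and $\bfm\in[-1,1]^\ell$ with first coordinate $m$. Insert the field $\bh=h\bfm/|\bfm|$, choosing any direction if $\bfm=0$. Recall that (\ref{eqn:parisi}) is at most $\Psi_\beta(T,h)$. By concentration, the pairs $(x,y)$ with $(|y|^2/N,\bfm(x))$ in a small neighbourhood of $(T,\bfm)$ contribute at most
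\[\tfrac12|\bfm|^2+R(T)+\Psi_\beta(T,h)-h|\bfm|\]
to the profile, up to an error which vanishes with the size of the neighbourhood. The infimum over $h$ is at most $f_\beta(|\bfm|)$ if $|\bfm|\le1$, and is $-\infty$ otherwise. Values of $T$ outside a large compact subset of $(0,\infty)$ are negligible. Since $|\bfm|\ge m$, a finite cover gives the bound.

For (b), take $\xi^1=\one$ and write $\rho=\rho(m)$. We first bound the effect of an independent standard Gaussian field $b$. In the notation of (\ref{eqn:split}), let
\[q(r,r')=\E\max_{x\in\Sigma(m)}\Big\{r\,\frac{g\cdot x^\perp}N+r'\,\frac{|G'x^\perp|}{\sqrt N}\Big\},\qquad r,r'\ge0.\]
Write the norm of (\ref{eqn:split}) as a maximum over unit vectors, and let $\theta$ be their first coordinate. Since $\theta g+\lambda b$ has the law of $\sqrt{\theta^2+\lambda^2}\,g$, Gaussian concentration gives
\begin{equation}
\E\max_{x\in\Sigma(m)}\Big\{\frac{|Gx|}{\sqrt N}+\lambda\,\frac{b\cdot x}N\Big\}=\max_{|\theta|\le1}\Big\{am\theta+q\big(\sqrt{\theta^2+\lambda^2},\sqrt{1-\theta^2}\big)\Big\}+o(1).\label{eqn:field}
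\end{equation}
The case $\lambda=0$ and homogeneity of $q$ show that $amr+q(r,r')\le(\rho+o(1))\sqrt{r^2+r'^2}$. Since $\sqrt{\theta^2+\lambda^2}-\theta\ge\sqrt{1+\lambda^2}-1$, the limit superior of (\ref{eqn:field}) is at most
\[am+(\rho-am)\sqrt{1+\lambda^2}\le\rho\sqrt{1+(1-am/\rho)\lambda^2}\le\rho\sqrt{1+2\lambda^2/\pi}.\]
Here we used concavity of the square root, and then $am/\rho\ge\frac38>1-\frac2\pi$, which follows from (\ref{eqn:rho}).

Now realise $\xi^k$, for $2\le k\le\ell$, as the vector of signs of a standard Gaussian vector $b^k$. Then $\xi^k=\sqrt{\pi/2}\,\E[b^k|\xi^k]$. By Jensen's inequality, for every $\bh=(h_2,\ldots,h_\ell)$,
\[\E\max_{x\in\Sigma(m)}\Big\{\frac{|Gx|}{\sqrt N}+\sum_{k=2}^\ell h_k\frac{x\cdot\xi^k}N\Big\}\le\rho\sqrt{1+|\bh|^2}+o(1).\]
The maximum concentrates around its mean. Taking a fine finite net of the unit vectors $(1,\bh)/\sqrt{1+|\bh|^2}$, we find that $|Gx|^2/N+\sum_{k=2}^\ell(x\cdot\xi^k/N)^2\le\rho^2+o(1)$ in probability, uniformly on $\Sigma(m)$. This is the required bound.
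\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:temp}]
Under either hypothesis of Lemma \ref{lem:universal}, Lemma \ref{lem:mixed} shows that $|F^1_N(\beta,m)-f_\beta(m)|\le\delta$ with overwhelming probability, for every $\delta>0$. By symmetry and a union bound, the same holds for all $k\le M$ at once. The Gaussian versions supply hypothesis (a) for Theorem \ref{thm:temp} and Theorem \ref{thm:main}(ii), and hypothesis (b) at both $m$ and $m'$ for Theorem \ref{thm:main}(i). Their conclusions therefore transfer to Bernoulli patterns. The numerical bounds follow from (\ref{eqn:Amax}) and $\AGS<\alpha_c\le\alpha_0$.
\end{proof}

\begin{remark}
\label{rem:newman}
\citet{newman} asks for a barrier of order $N$ above the pattern itself, which confines any energy-decreasing single-flip dynamics started at the pattern. This stronger property holds for all $\alpha\le0.129$. Indeed, take $m=\mu(1.85)<0.93569$, for which $w(m)<0.14414$. If $0.03\le\alpha\le0.129$, then hypothesis (b) holds at $m$ and at $1$, and (\ref{eqn:rho}) gives
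\[2f_\infty(m)\le m^2+\big(a+w(m)\big)^2<1+\alpha=2f_\infty(1).\]
Smaller loads are covered by Newman's theorem. The constant agrees with the first-level value found by \citet{stojnic} for this criterion.
\end{remark}

\begin{thebibliography}{99}

\bibitem[Ali et al.(2026)]{ali} A.~Ali, J.~Boursier, H.-B.~Chen, F.-H.~Ho, V.~Issa and J.-C.~Mourrat (2026). Free energy of the Hopfield model. arXiv:2611.03306.

\bibitem[Amit et al.(1985)]{ags} D.~J.~Amit, H.~Gutfreund and H.~Sompolinsky (1985). Storing infinite numbers of patterns in a spin-glass model of neural networks. \textit{Phys. Rev. Lett.} 55, 1530--1533.

\bibitem[Auffinger and Chen(2015)]{ac15} A.~Auffinger and W.-K.~Chen (2015). The Parisi formula has a unique minimizer. \textit{Comm. Math. Phys.} 335, 1429--1444.

\bibitem[Auffinger and Chen(2017)]{ac17} A.~Auffinger and W.-K.~Chen (2017). Parisi formula for the ground state energy in the mixed $p$-spin model. \textit{Ann. Probab.} 45, 4617--4631.

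\bibitem[Barra and Durante(2026)]{barradurante} A.~Barra and F.~Durante (2026). Existence of the thermodynamic limit for the Hopfield model. arXiv:2610.41938.

\bibitem[Camilli et al.(2026)]{ccm} F.~Camilli, P.~Contucci and E.~Mingione (2026). The solution of the Hopfield model with Gaussian patterns. arXiv:2610.32618.

\bibitem[Carmona and Hu(2006)]{carmonahu} P.~Carmona and Y.~Hu (2006). Universality in Sherrington-Kirkpatrick's spin glass model. \textit{Ann. Inst. H. Poincar\'e Probab. Statist.} 42, 215--222.

\bibitem[Crisanti et al.(1986)]{cag} A.~Crisanti, D.~J.~Amit and H.~Gutfreund (1986). Saturation level of the Hopfield model for neural network. \textit{Europhys. Lett.} 2, 337--341.

\bibitem[Feng et al.(2001)]{fst} J.~Feng, M.~Shcherbina and B.~Tirozzi (2001). On the critical capacity of the Hopfield model. \textit{Comm. Math. Phys.} 216, 139--177.

\bibitem[Fu and Sohn(2026)]{fusohn} Fu and Sohn (2026). Parisi formula for Ising and spherical perceptrons. Preprint.

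\bibitem[Hopfield(1982)]{hopfield} J.~J.~Hopfield (1982). Neural networks and physical systems with emergent collective computational abilities. \textit{Proc. Natl. Acad. Sci. USA} 79, 2554--2558.

\bibitem[Jagannath and Tobasco(2016)]{jt} A.~Jagannath and I.~Tobasco (2016). A dynamic programming approach to the Parisi functional. \textit{Proc. Amer. Math. Soc.} 144, 3135--3150.

\bibitem[Loukianova(1994)]{loukianova94} D.~Loukianova (1994). Capacit\'e de m\'emoire dans le mod\`ele de Hopfield. \textit{C. R. Acad. Sci. Paris S\'er. I} 318, 157--160.

\bibitem[Loukianova(1997)]{loukianova97} D.~Loukianova (1997). Lower bounds on the restitution error in the Hopfield model. \textit{Probab. Theory Related Fields} 107, 161--176.

\bibitem[Newman(1988)]{newman} C.~M.~Newman (1988). Memory capacity in neural network models: rigorous lower bounds. \textit{Neural Networks} 1, 223--238.

\bibitem[OpenAI(2026)]{openai} OpenAI (2026). The free energy of the spherical random perceptron. Preprint, github.com/openai/math.

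\bibitem[Shiino and Fukai(1992)]{shiinofukai} M.~Shiino and T.~Fukai (1992). Self-consistent signal-to-noise analysis and its application to analogue neural networks with asymmetric connections. \textit{J. Phys. A} 25, L375--L381.

\bibitem[Steffan and K\"uhn(1994)]{steffankuhn} H.~Steffan and R.~K\"uhn (1994). Replica symmetry breaking in attractor neural network models. \textit{Z. Phys. B} 95, 249--260.

\bibitem[Stojnic(2024)]{stojnic} M.~Stojnic (2024). Capacity of the Hebbian-Hopfield network associative memory. arXiv:2403.01907.

\bibitem[Talagrand(1995)]{talagrand95} M.~Talagrand (1995). Concentration of measure and isoperimetric inequalities in product spaces. \textit{Publ. Math. IH\'ES} 81, 73--205.

\bibitem[Talagrand(1998)]{talagrand98} M.~Talagrand (1998). Rigorous results for the Hopfield model with many patterns. \textit{Probab. Theory Related Fields} 110, 177--276.

\bibitem[Tokita(1994)]{tokita} K.~Tokita (1994). The replica-symmetry-breaking solution of the Hopfield model at zero temperature: critical storage capacity and frozen field distribution. \textit{J. Phys. A} 27, 4413--4424.

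\bibitem[Zhao(2011)]{zhao} J.~Y.~Zhao (2011). The Hopfield model with superlinearly many patterns. arXiv:1108.4771.

\end{thebibliography}

\end{document}
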